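# Distinct triangle areas in space and repeated areas in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ non-collinear points in $\mathbb R^3$ determine $n^{1-o(1)}$ distinct triangle areas, even among triangles with a common side. This is the conjectured exponent; the previous exponent was $2/3$. The result extends to simplices of codimension one in every dimension, and in the plane it gives an explicit near-linear bound for pinned distances. We also prove that $n$ points in the plane span $O(n^{13/6})$ unit-area triangles, improving $O(n^{20/9})$.

## 1. Introduction

**Distinct areas.** Pinchasi [P] proved that $n$ non-collinear points in the plane determine at least $\lfloor (n-1)/2\rfloor$ distinct triangle areas. Equally spaced points on two parallel lines attain this bound. The same bound is conjectured in $\mathbb R^3$ (see [DST, §1]). The best previous result known to us is the lower bound $n^{2/3-o(1)}$ of Dumitrescu, Sharir and Tóth [DST]. We prove the conjecture up to a factor $n^{o(1)}$.

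**Theorem 1.** *Let $d\ge2$, and let $P\subset\mathbb R^d$ be a set of $n\ge3$ points whose affine hull has dimension at least $d-1$. Then $P$ spans at least*
$$n\exp\left(-C_d\sqrt{\log n\,\log\log n}\right)$$
*simplices of dimension $d-1$ that share a facet and have distinct nonzero volumes. In particular, $n$ non-collinear points in $\mathbb R^3$ span $n^{1-o(1)}$ triangles with a common side and distinct areas.*

The case $d=2$ is Erdős's pinned distance problem. There, Katz and Tardos [KT] obtained the exponent $0.8641$, and OpenAI [O] recently obtained $n^{1-o(1)}$ without an explicit rate. Theorem 1 supplies a rate.

**Repeated areas.** In 1967 Oppenheim asked how many unit-area triangles $n$ points in the plane can span. Erdős and Purdy [EP] constructed sets with $\Omega(n^2\log\log n)$ such triangles and proved the upper bound $O(n^{5/2})$. The exponent was lowered to $7/3$ by Pach and Sharir [PS], to $44/19$ in [DST], to $9/4+\varepsilon$ by Apfelbaum and Sharir [AS], and to $20/9$ by Raz and Sharir [RS].

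**Theorem 2.** *Any $n$ points in the plane span $O(n^{13/6})$ unit-area triangles.*

We do not obtain the exact bound $\lfloor(n-1)/2\rfloor$ in space, or the bound $n^{2+o(1)}$ for unit areas.

**Methods.** The squared area of a triangle in $\mathbb R^3$ is a constant multiple of the resultant of two binary quadratic forms. We show that resultants take many values.

From [O] we take three ideas: passing to a number field, deriving a variance bound from the product formula, and using the fact that small clusters inherit repeated values. The argument in [O] uses that, on a circle, each of the two factors of the squared distance determines the other. A resultant has four factors and an uncontrolled leading coefficient, so this is unavailable. We instead use positive semidefinite kernels, a random four-cycle that eliminates the leading coefficient, and a quantitative descent. No result of [O] is assumed.

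Theorem 2 is proved independently in Section 6. It combines the reduction of Raz and Sharir with a two-dimensional version of the proximity method of Solymosi and Zahl [SZ].

We write $[z,w]$ for the determinant of two vectors with two coordinates, $a\wedge b$ for $\min(a,b)$, and $a\ll b$ for $a=O(b)$. Implied constants are absolute, except in the deduction of Theorem 1, where they may depend on $d$.

## 2. An algebraic theorem

A *system* is a nonempty finite set $X$ together with nonzero vectors $z_1(x),z_2(x)\in\mathbb C^2$, called the *roots* of $x$, and weights $\gamma(x)\in\mathbb C^*$. A system has one of two types, specified by an index set $J$:

- type I: $J=\{(1,1),(2,2)\}$;
- type II: $J=\{1,2\}^2$.

We put
$$R(x,y)=\prod_{(i,j)\in J}[z_i(x),z_j(y)],\qquad F(x,y)=\gamma(y)R(x,y),$$
and we require $R(x,y)\ne0$ whenever $x\ne y$. In type II, $R(x,y)$ is the resultant of the quadratic forms $f_x$ and $f_y$, where $f_x(z)=[z,z_1(x)][z,z_2(x)]$.

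The level sets of $F(b,\cdot)$ on $X$ are the *$b$-classes*. One of them is $\{b\}$. Let $s(b,c)$ be the size of the $b$-class of $c$, and define
$$\tau(X)=\sum_{b\in X}|F(b,X)|=\sum_{b,c\in X}\frac1{s(b,c)},\qquad \delta(X)=\frac{\tau(X)}{|X|^2}.$$
Always $\delta(X)\ge1/|X|$. Every nonempty $Y\subset X$ is a system, and $\tau(Y)\le\tau(X)$.

**Theorem 3.** *Every system of size $n\ge3$ satisfies $\delta(X)\ge\exp(-C\sqrt{\log n\log\log n})$.*

*Proof of Theorem 1.* For $d=2$, identify the plane with $\mathbb C$. Use type I with $z_1(x)=(x,1)$, $z_2(x)=(\bar x,1)$ and $\gamma=1$. Then $F(x,y)=|x-y|^2$, and Theorem 3 applies.

For $d\ge3$ we use the weak Dirac theorem [B, ST]: in any non-collinear set of $m$ points, some point lies on $\gg m$ spanned lines. By generic projection, this holds in every real projective space.

We choose affinely independent $a_1,\dots,a_{d-2}\in P$ successively, so that for each $j$ there are $\gg n$ distinct $j$-flats $\operatorname{aff}(a_1,\dots,a_j,p)$ with $p\in P$. The weak Dirac theorem gives $a_1$. For $j\le d-3$, view these $j$-flats as points of a projective space. They span dimension at least $d-1-j\ge2$, so the theorem gives $a_{j+1}$.

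Put $a_1$ at the origin and project orthogonally along $\operatorname{aff}(a_1,\dots,a_{d-2})$. We obtain a set $X\subset\mathbb R^3$ of $\gg n$ pairwise non-parallel nonzero vectors. If $b,c\in P$ project to $p,q$, then the volume of $a_1\cdots a_{d-2}bc$ is a fixed positive multiple of $|p\times q|$. Set
$$f_p(S,T)=(p_1+ip_2)S^2+2p_3ST-(p_1-ip_2)T^2.$$
The resultant of quadratic forms with coefficients $(a,b,c)$ and $(a',b',c')$ is $(ac'-a'c)^2-(ab'-a'b)(bc'-b'c)$. Hence
$$\operatorname{Res}(f_p,f_q)=-4|p\times q|^2.$$
Factor the forms $f_p$ and apply Theorem 3 in type II. ∎

Theorem 3 follows from a descent step.

**Proposition 4.** *There is an absolute constant $A\ge1$ with the following property. Let $X$ be a system of size $n$ defined over a number field. Suppose that $\lambda\ge\max(A,\log n)$ and $\delta(X)\le\lambda^{-A}$. Then some nonempty $S\subset X$ satisfies*
$$|S|\le\delta(X)^{1/10}n,\qquad \delta(S)\le\lambda^A\delta(X).$$

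*Proof of Theorem 3.* Consider the $\mathbb Q$-algebra generated by the coordinates of the roots, the numbers $\gamma(x)^{\pm1}$, and the numbers $R(x,y)^{-1}$ for $x\ne y$. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$. Applying it produces a system and can only merge classes. So we may assume that $X$ is defined over a number field.

We may also assume that $n$ is large. Put $\lambda=\log n$ and $u=\sqrt{\lambda\log\lambda}$, and suppose that $\delta(X)<e^{-12Au}$. Apply Proposition 4 repeatedly, a total of $\lfloor10\lambda/u\rfloor+1\le11u/\log\lambda$ times. Throughout, $\delta\le e^{-Au}\le\lambda^{-A}$, so each application is allowed and multiplies the size by at most $e^{-u/10}$. We end with a nonempty set of size less than $1$, a contradiction. ∎

Sections 3–5 prove Proposition 4. We take $A$ sufficiently large; no implied constant depends on $A$.

## 3. Heights

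### 3.1. Notation

Fix a number field $\mathbb K$ over which $X$ is defined. At each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\mathbb Q$, and give $v$ the weight $[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. Write $\int dv$ for the weighted sum over places, and put $\|f\|=\int|f_v|\,dv$.

Let $\iota_v$ be $1$ at archimedean places and $0$ elsewhere, so that $\|\iota\|=1$. The product formula [BG, §1.4] states that $\int\log|\alpha|_v\,dv=0$ for $\alpha\in\mathbb K^*$.

For nonzero $z\in\mathbb K^2$, let $|z|_v$ be the Euclidean norm at archimedean places and the maximum norm elsewhere. Define
$$h(z)=\int\log|z|_v\,dv\ge0,\qquad \omega_v(z,w)=-\log\frac{|[z,w]|_v}{|z|_v|w|_v}\ge0.$$
Both are invariant under scaling of the vectors. The function $e^{-\omega_v}$ is the chordal metric on the projective line. At finite places it is an ultrametric. At archimedean places it is Euclidean distance on a sphere of diameter $1$. Thus
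$$\omega_v(z,w)\wedge\omega_v(z,w')\le\omega_v(w,w')+\iota_v.\tag{1}$$

For distinct $x,y\in X$, put
$$D^i_v(x,y)=\sum_{j:(i,j)\in J}\omega_v(z_i(x),z_j(y)),\qquad D=D^1+D^2,\qquad h(x)=\sum_{(i,j)\in J}h(z_i(x)).$$
Set $D^i(x,x)=0$. The function $D$ is symmetric, and the product formula gives
$$\|D(x,y)\|=h(x)+h(y)\qquad(x\ne y).\tag{2}$$
Let $g_v(c)=-\log|\gamma(c)|_v-\sum_{(i,j)\in J}\log|z_j(c)|_v$. If $c$ and $c'$ lie in the same $b$-class, then at every place
$$D(b,c)+g(c)=D(b,c')+g(c').\tag{3}$$

A *change of coordinates* applies one matrix in $GL_2(\mathbb K)$ to all the $z_1(x)$ and one to all the $z_2(x)$. In type II the two matrices must be equal. Such a change preserves the classes but may alter heights.

### 3.2. Making the heights comparable

**Lemma 5.** *Let $n\ge12$ and $H\ge1$. Suppose that $U,B\subset X$ each have at least $n/4$ elements, with $h\le H$ on $U$ and $h\ge n^3H$ on $B$. Then $\delta(X)\gg1$.*

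*Proof.* For $b\in B$ and any nonnegative function $f$ on the places, we claim that
$$\sum_{c\in U}\|f\wedge D(b,c)\|\le4\|f\|+12n^2H\le4\|f\|+h(b).\tag{4}$$
Fix $(i,j)\in J$ and $v$, and let $c^*\in U$ maximize $\omega_v(z_i(b),z_j(c))$. By (1), the value at any other $c$ is at most $D_v(c,c^*)+\iota_v$. Therefore
$$\sum_{c\in U} f_v\wedge\omega_v(z_i(b),z_j(c))\le f_v+\sum_{c,c'\in U}\bigl(D_v(c,c')+\iota_v\bigr).$$
Integrating and summing over $J$ proves (4).

For $c\in U$, define a graph on $B$. Join distinct $b,b'$ if, in at least one of their two orders,
$$h(b')\le4h(b)\quad\text{and}\quad\|(D(b,b')+\iota)\wedge D(b,c)\|\ge h(b)/80.$$
By (2) and (4), each pair is joined for only $O(1)$ values of $c$. So for at least half of the $c\in U$ the graph has $O(n)$ edges, and hence has an independent set $B_c$ of size $\gg n$. Fix such a $c$.

Consider the pairs $(b,c')\in B_c\times U$ with $F(b,c)=F(b,c')$. Call such a pair *good* if $\|D(b,c)\wedge D(b,c')\|\le h(b)/2$. Since $h(b)\le\|D(b,c)\|\le2h(b)$, inequality (4) shows that each $b$ occurs in only $O(1)$ pairs that are not good.

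Suppose that one $c'$ occurs in five good pairs. Put $G=\max(g(c')-g(c),0)$. By (3), each of the five elements $b$ satisfies
$$G=D(b,c)-D(b,c)\wedge D(b,c'),\qquad h(b)/2\le\|G\|\le2h(b).$$
In particular, their heights are within a factor $4$ of each other. At a given place, each of the five has some $(i,j)\in J$ with $\omega_v(z_i(b),z_j(c))\ge G_v/4$. Two of them, say $b$ and $b'$, have the same $(i,j)$. Then (1) gives
$$(D_v(b,b')+\iota_v)\wedge D_v(b,c)\ge G_v/4.$$
For one of the ten pairs, the integral of the left side is therefore at least $\|G\|/40\ge h(b)/80$. This contradicts the independence of $B_c$.

So there are $O(n)$ pairs $(b,c')$ in all. If $s_U(b,c)$ counts the elements of $U$ in the $b$-class of $c$, then Cauchy–Schwarz gives $\sum_{b\in B_c}1/s_U(b,c)\gg n$. Summing over $c$ gives $\tau(X)\gg n^2$. ∎

**Lemma 6.** *After changing coordinates and replacing $X$ by a subset of at least a quarter of its size, there is an $H\ge1$ such that:*

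*(a) $h(x)\le H$ for all $x\in X$;*

*(b) after any further change of coordinates, $\gg n/\lambda$ elements satisfy $1+h(x)\gg H$.*

*Proof.* Let $H_m$ be the infimum, over all changes of coordinates, of the $m$-th smallest value of $1+h$. Put $m_0=\lceil n/4\rceil$. Since $\delta(X)$ is small, Lemma 5 gives $H_m\le3n^3H_{m_0}$ for $m\le3n/4$.

Let $q=\lceil\log n\rceil$ and $w=\lfloor n/(3q)\rfloor$. Then some $m=m_0+jw$ with $0\le j<q$ satisfies
$$H_{m+w}\le(3n^3)^{1/q}H_m\ll H_m.$$
Choose coordinates in which $m+w$ elements have height at most $H=2H_{m+w}$, and keep those elements. In any coordinates, at least $w$ of them satisfy $1+h\ge H_m\gg H$. ∎

From now on $X$, $n$ and $\delta$ refer to this subset. The value of $\delta$ has grown by a factor of at most $16$, so
$$1/n\le\delta\le16\lambda^{-A}.$$

### 3.3. Cross-ratios detect the height

Put $R_i(x,y)=\prod_{j:(i,j)\in J}[z_i(x),z_j(y)]$. Let $i^*=i$ in type I and $i^*=1$ in type II. Define
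$$\rho_i(x,x',y,y')=\frac{R_i(x,y)R_{i^*}(x',y')}{R_i(x,y')R_{i^*}(x',y)},\qquad \Theta=\sum_{i=1}^2\mathbb E\,\bigl\|\log|\rho_i|\bigr\|,$$
where the average is over quadruples of distinct elements. For such a quadruple, the norms of the roots cancel and
$$-\log|\rho_i|=D^i(x,y)-D^i(x,y')-D^{i^*}(x',y)+D^{i^*}(x',y').\tag{5}$$

**Lemma 7.** $\Theta\gg H/\lambda$.

*Proof.* We first show that $\Theta\gg1$. Take distinct elements $x',y',x_1,\dots,x_{10}$ and an archimedean place $v$. The matrix $R_1(x_k,x_l)$ has rank at most $3$ and zero diagonal. Hence the matrix
$$M_{kl}=|\rho_1(x_k,x',x_l,y')|_v^2$$
has rank at most $9$ and zero diagonal. The $10\times10$ matrix with zero diagonal and all other entries $1$ has all singular values at least $1$. So $|M_{kl}-1|\ge1/9$ for some $k\ne l$. Averaging over the twelve elements and over archimedean places gives $\Theta\gg1$.

By Lemma 6(b), it now suffices to find coordinates in which the average height, after omitting at most seven elements, is $O(1+\Theta)$. We use a consequence of the triangle inequality at each place: if the coordinates of a nonzero vector are fixed integer polynomials in nonzero numbers $\alpha_1,\dots,\alpha_k$, then its height is $O(1+\sum_l\|\log|\alpha_l|\|)$.

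*Type I.* Fix $x',y,y'$ so that the average over the remaining $x$ of $\sum_i\|\log|\rho_i|\|$ is at most $\Theta$. Here $\rho_i$ is an ordinary cross-ratio, so a change of coordinates makes $z_i(x)$ proportional to $(\rho_i,1)$. This gives the required bound.

*Type II.* Suppose first that more than half of the forms $f_x$ lie in a two-dimensional space. Let $u(x)$ be their coordinate vectors in that space. On this subset, $R(x,y)$ is a nonzero constant times $[u(x),u(y)]^2$. For $c\ne c'$, the equation $F(b,c)=F(b,c')$ then has at most two solutions $b$. So the average of $s(b,c)$ within the subset is at most $3$. This gives $\delta\gg1$, a contradiction.

Thus three random distinct forms are linearly independent with probability at least $1/2$. By Markov's inequality, we can fix distinct $y_0,y_1,y_2,x_0,x_1,x_2,x_3$ so that $f_{y_0},f_{y_1},f_{y_2}$ are independent and
$$\sum_{i,l\in\{1,2\}}\bigl\|\log|\rho_i(x,x_0,y_l,y_0)|\bigr\|\ll\Theta$$
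holds for $x=x_1,x_2,x_3$, and also on average over the other $n-7$ elements $x$.

Put $w_k=z_1(x_k)$ and $\Phi(z)=(f_{y_l}(z)/f_{y_l}(w_0))_{l=0,1,2}$. Then
$$\Phi(z_i(x))\ \text{ is proportional to }\ \bigl(1,\rho_i(x,x_0,y_1,y_0),\rho_i(x,x_0,y_2,y_0)\bigr).$$
By the Vandermonde identity, the determinant $\Delta(z,z')=\det(\Phi(w_0),\Phi(z),\Phi(z'))$ is a nonzero constant times $[w_0,z][w_0,z'][z,z']$. Change coordinates by
$$z\mapsto\bigl([z,w_1][w_2,w_3],\ [z,w_3][w_2,w_1]\bigr).$$
If $z$ is a root of one of the other $n-7$ elements, its image is proportional to
$$\bigl(\Delta(z,w_1)\Delta(w_2,w_3),\ \Delta(z,w_3)\Delta(w_2,w_1)\bigr).$$
Up to scaling, this is a pair of fixed integer polynomials in eight of the numbers $\rho_i$ above. Its average height is therefore $O(1+\Theta)$. ∎

## 4. Unusually close pairs carry much of the height

In this section $x,y$ are independent uniform elements of $X$. Put
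$$m_v=\mathbb E D_v(x,y)+\iota_v,$$
so that $\|m\|\le3H$. We ignore places with $m_v=0$, since $D_v$ vanishes there. Define
$$T(L)=\frac1H\int\mathbb E\left[D_v(x,y)\mathbf 1_{D_v(x,y)>Lm_v}\right]dv\le2,\qquad L_*=\delta^{-1/4}\le n^{1/4}.$$

**Lemma 8.** $T(L_*)\ge\lambda^{-81}$.

*Proof.* Put $\eta=T(L_*)+1/L_*$. We will bound $\Theta$ from above in terms of $\eta$. Throughout, $1\le L\le L_*$.

**Step 1: positive semidefinite approximations.** For $t>0$ and a finite place, let $\kappa_{v,t}(z,w)=\mathbf 1_{\omega_v(z,w)>t}$. At an archimedean place, let
$$\kappa_{v,t}(z,w)=\frac{e^{-2t}u}{1-(1-e^{-2t})u},\qquad u=1-e^{-2\omega_v(z,w)}=\frac{|\langle z,w\rangle|^2}{|z|_v^2|w|_v^2}.$$
Both kernels are positive semidefinite. The first is the indicator of an equivalence relation. The second is a power series with nonnegative coefficients in the positive semidefinite kernel $u$.

They take values in $[0,1]$, equal $1$ on the diagonal, and are nonincreasing in $t$. At archimedean places, $\int_0^\theta\kappa_{v,t}\,dt=-\frac12\log(1-u+e^{-2\theta}u)$. At every place, therefore:

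- $\int_0^\infty\kappa_{v,t}\,dt=\omega_v$;
- if $\omega_v\le\theta$, then $\int_{2\theta}^\infty\kappa_{v,t}\,dt\le\iota_ve^{-2\theta}$;
- if $\omega_v>t\ge\iota_v$, then $\kappa_{v,t}\ge1/3$.

For each $v,t$, choose unit vectors $\psi_i(x)$ in a real inner product space with
$$\langle\psi_i(x),\psi_j(y)\rangle=\mathbf 1_{(i,j)\in J}\,\kappa_{v,t}(z_i(x),z_j(y)).$$
For each $v,L$, choose vectors $\Psi_i(x)$ whose inner products are the integrals of these over $0<t<2Lm_v$. Thus $|\Psi_i(x)|^2=2Lm_v$. Put $\psi=\psi_1+\psi_2$ and $\Psi=\Psi_1+\Psi_2$, and write $\bar\psi,\bar\Psi$ for their averages over $X$.

The first two properties above give
$$\mathbb E\,\bigl\|D^i(x,y)-\langle\Psi_i(x),\Psi(y)\rangle\bigr\|\ll H\left(T(L)+e^{-2L}+\frac Ln\right)\ll H\left(T(L)+\frac1L\right).\tag{6}$$
The term $L/n$ accounts for $x=y$. Also, $\langle\Psi(x),\Psi(y)\rangle\le D(x,y)$ whenever $x\ne y$.

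**Step 2: a random four-cycle.** Choose $b,c$ independently and uniformly. Choose $c'$ uniformly from the $b$-class of $c$. Finally, let $b'$ be a conditionally independent copy of $b$ given $(c,c')$.

Each of $(b,c)$, $(b,c')$, $(b',c)$ and $(b',c')$ is uniform on $X^2$. By (3),
$$D(b,c)+D(b',c')=D(b,c')+D(b',c).\tag{7}$$

We have $\Pr(c=c')=\mathbb E[1/s(b,c)]=\delta$. We also have $\Pr(b=b')\le2\sqrt\delta$. Indeed, the values of $(c,c')$ with probability below $\sqrt\delta/n^2$ have total probability at most $\sqrt\delta$. Given any other value, the conditional probability of a particular $b$ is at most $1/(\sqrt\delta\,s(b,c))$, and the expectation of this bound is $\sqrt\delta$.

Let $\mathcal F$ denote conditioning on $b$ and the $b$-class of $c$. Let $\mathcal G$ denote conditioning on $(c,c')$. Then $c,c'$ are i.i.d. given $\mathcal F$, and $b,b'$ are i.i.d. given $\mathcal G$. Define
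$$\begin{aligned}V_{v,t}&=\mathbb E\bigl|\mathbb E[\psi(c)\mid\mathcal F]-\bar\psi\bigr|^2+\mathbb E\bigl|\mathbb E[\psi(b)\mid\mathcal G]-\bar\psi\bigr|^2\\&=\mathbb E\langle\psi(c),\psi(c')\rangle+\mathbb E\langle\psi(b),\psi(b')\rangle-2\,\mathbb E\langle\psi(x),\psi(y)\rangle.\end{aligned}$$
Integrate the last line over $0<t<2L_*m_v$ and over $v$. By (2), each of the first two expectations contributes at most $2\mathbb Eh+O(\sqrt\delta L_*H)$. By (2) and (6), the third expectation contributes at least $2\mathbb Eh-O(\eta H)$. The main terms cancel, and $\sqrt\delta L_*=1/L_*$. Hence
$$\int\!\!\int_0^{2L_*m_v}V_{v,t}\,dt\,dv\ll\eta H.\tag{8}$$

**Step 3: intermediate scales.** We claim that
$$T(L)\ll\eta+L^{-1/2}.\tag{9}$$
We may assume $L\ge16$. Then
$$H\bigl(T(L)-T(L_*)\bigr)\le16\int\!\!\int_{Lm_v/16}^{L_*m_v}\Pr\bigl(D_v(b,c)>8t\bigr)\,dt\,dv.$$
Write $k(x,y)=\langle\psi(x),\psi(y)\rangle\ge0$. In the range of integration, $D_v(x,y)>4t$ implies $k(x,y)\ge1/3$. By (7), $D_v(b,c)>8t$ implies $D_v(b,c')>4t$ or $D_v(b',c)>4t$. Therefore
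$$\begin{aligned}\Pr(D_v(b,c)>8t)&\ll\mathbb E[k(b,c)k(b,c')]+\mathbb E[k(b,c)k(b',c)]\\&=\mathbb E\langle\psi(b),\mathbb E[\psi(c)\mid\mathcal F]\rangle^2+\mathbb E\langle\psi(c),\mathbb E[\psi(b)\mid\mathcal G]\rangle^2\\&\ll V_{v,t}+\mathbb E\langle\psi(x),\bar\psi\rangle^2\\&\ll V_{v,t}+|\bar\psi|^3.\end{aligned}$$
The last step uses that $\langle\psi(x),\bar\psi\rangle$ lies in $[0,2|\bar\psi|]$ and has mean $|\bar\psi|^2$.

Now $|\bar\psi|^2\le p_t+4/n$, where $p_t=\mathbb E[k(x,y)\mathbf 1_{x\ne y}]$. The function $p_t$ is nonincreasing and has integral at most $m_v$, so $p_t\le m_v/t$. Thus the integral of $|\bar\psi|^3$ over our range of $t$ is $O(m_vL^{-1/2})$. Together with (8), this proves (9).

**Step 4: the centered kernel is small.** Put
$$K_v^L(x,y)=\langle\Psi(x)-\bar\Psi,\Psi(y)-\bar\Psi\rangle.$$
By (6), (7) and (9),
$$\mathbb E\,\bigl\|\langle\Psi(b)-\Psi(b'),\Psi(c)-\Psi(c')\rangle\bigr\|\ll H(\eta+L^{-1/2}).$$
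Average over $b'$ given $(b,c,c')$. By Jensen's inequality, the bound persists with $\Psi(b')$ replaced by $\mathbb E[\Psi(b)\mid\mathcal G]$. Replacing this vector by $\bar\Psi$ costs $O(H\sqrt{L\eta})$, by Cauchy–Schwarz, (8), and $|\Psi|^2\le8Lm_v$.

Next average over $c'$ given $(b,c)$. This replaces $\Psi(c')$ by $\mathbb E[\Psi(c)\mid\mathcal F]$, which we replace by $\bar\Psi$ at the same cost. We obtain
$$\mathbb E\|K^L(x,y)\|\ll H\bigl(L^{-1/2}+\sqrt{L\eta}\bigr).\tag{10}$$

**Step 5: comparison with Lemma 7.** Let $L\le L'\le L_*$, and use the vectors $\Psi$ belonging to $L$. By (5), (6) and (9),
$$\Theta\ll H(\eta+L^{-1/2})+\sum_i\mathbb E\,\bigl\|\langle\Psi_i(x),\Psi(y)-\bar\Psi\rangle\bigr\|.$$
Let $\sigma_v$ be the largest eigenvalue of the covariance matrix of $\Psi(y)$. Both $K_v^L$ and $K_v^{L'}-K_v^L$ are positive semidefinite, so the mean of their product is nonnegative. Hence
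$$\sigma_v^2\le\mathbb E(K_v^L)^2\le\mathbb E[K_v^LK_v^{L'}]\ll Lm_v\,\mathbb E|K_v^{L'}|.$$
It follows that
$$\mathbb E\bigl|\langle\Psi_i(x),\Psi(y)-\bar\Psi\rangle\bigr|\le(2Lm_v\sigma_v)^{1/2}\ll(Lm_v)^{3/4}\bigl(\mathbb E|K_v^{L'}|\bigr)^{1/4}.$$
Hölder's inequality and (10) now give
$$\Theta/H\ll\eta+L^{-1/2}+L^{3/4}\bigl(L'^{-1/2}+\sqrt{L'\eta}\bigr)^{1/4}.$$
Take $L=\lambda^4$ and $L'=\lambda^{40}$. If $\eta\le\lambda^{-80}$, then $\Theta\ll H/\lambda^2$, which contradicts Lemma 7 because $\lambda\ge A$. So $\eta>\lambda^{-80}$. Since $1/L_*\le2\lambda^{-A/4}$, the lemma follows. ∎

## 5. Proof of Proposition 4

Put $\varepsilon=\lambda^{-81}$ and $M=\lambda^{83}$.

**Controlling the weights.** We apply the standard ball-growing argument [Aw] to the pseudometric $\|g(c)-g(c')\|$. By (2) and (3), every class has diameter at most $4H$.

Choose a center $o$ among the remaining elements. Let $B_j$ be the set of remaining elements within distance $4Hj$ of $o$. Take the least $j\ge0$ with $|B_{j+1}|\le(1+\varepsilon/8)|B_j|$; necessarily $j\ll\lambda/\varepsilon$. Keep $B_j$ as a group, discard $B_{j+1}\setminus B_j$, and repeat on the elements outside $B_{j+1}$.

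The union $Y$ of the groups omits at most $\varepsilon n/8$ elements. Each class meets at most one group. For $c\in Y$, put $\tilde g(c)=g(c)-g(o)$, where $o$ is the center of its group. Then $\|\tilde g(c)\|\le MH$.

For $b\in Y$ and a $b$-class $Q\ne\{b\}$ meeting $Y$, define
$$G(b,Q)=D(b,c)+\tilde g(c)\qquad(c\in Q\cap Y).$$
By (3), this does not depend on $c$. Moreover,
$$\sum_{b,Q}\|G(b,Q)\|\le(M+2)H\delta n^2.\tag{11}$$

**Finding small clusters.** Let $\mathcal I$ denote integration over the places with $m_v>0$ and over $t\ge L_*m_v/32$. Pairs with a discarded element contribute at most $\varepsilon/2$ to $T(L_*)$. So Lemma 8 gives
$$\mathcal I\Bigl[\#\{(b,c)\in Y^2:D_v(b,c)>16t\}\Bigr]\gg\varepsilon Hn^2.\tag{12}$$

Call $S\subset X$ a *cluster* at $(v,t)$ if $D_v(x,y)>2t$ for all distinct $x,y\in S$. Then $2t|S|(|S|-1)\le n^2m_v$. In our range of $t$, this gives
$$|S|\ll n/\sqrt{L_*}=\delta^{1/8}n.\tag{13}$$

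Each pair counted in (12) has a *witness* $(i,j)\in J$ with $\omega_v(z_i(b),z_j(c))>4t$. For fixed $c$ and a fixed witness, the possible elements $b$ form a cluster, by (1). So each element belongs to $O(\delta^{1/8}n)$ of the pairs.

Let $Y_{v,t}=\{c\in Y:\tilde g_v(c)\ge-t\}$. Since $\mathcal I[|Y\setminus Y_{v,t}|]\le MHn$, replacing $Y$ by $Y_{v,t}$ in (12) loses $O(\delta^{1/8}MHn^2)$. For large $A$, (12) therefore remains true with this replacement.

Partition the projective line at $v$ into cells as follows.

- At a finite place, use the classes of the equivalence relation $\omega_v>4t$.
- At an archimedean place, intersect the sphere with a randomly translated cubic grid of side $e^{-3t}$. Include the average over translations in $\mathcal I$.

At archimedean places $t\ge L_*/32$ is large. So in both cases the cells have chordal diameter less than $e^{-2t}$, and two roots with $\omega_v>4t$ share a cell with probability at least $1/2$.

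In type II, take for each cell the set of elements of $Y_{v,t}$ with a root in that cell. In type I, do this separately for $z_1$ and for $z_2$. Let $\mathcal S_{v,t}$ be the family of those resulting sets that have at least two elements. All of them are clusters, and each element lies in at most two of them. By (12),
$$\mathcal I\Bigl[\sum_{S\in\mathcal S_{v,t}}|S|^2\Bigr]\gg\varepsilon Hn^2.\tag{14}$$

**Counting classes in the clusters.** Let $b,c$ be distinct elements of some $S\in\mathcal S_{v,t}$. The $b$-class $Q$ of $c$ satisfies $G_v(b,Q)>2t-t=t$. Allowing a factor $2$ for the classes $\{b\}$, we get
$$\tau(S)\le2\sum_{b\in S}\#\{Q:G_v(b,Q)>t\}.$$
By (11),
$$\mathcal I\Bigl[\sum_{S\in\mathcal S_{v,t}}\tau(S)\Bigr]\ll MH\delta n^2.$$
Comparing this with (14), we find a cluster $S$ with
$$\delta(S)\ll M\delta/\varepsilon=\lambda^{164}\delta.$$
By (13), $|S|\ll\delta^{1/8}n$. Taking $A$ large absorbs the implied constants and the factor $16$ from Lemma 6. This proves Proposition 4, and with it Theorems 3 and 1. ∎

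## 6. Unit-area triangles

Let $P$ be a set of $n$ points in the plane. Rotate so that their first coordinates are distinct, and rescale so that the area being counted is $1/2$. For $a\ne b$, define the line
$$\ell_{ab}=\{x:[b-a,x-a]=1\}=\{x:[b-a,x-b]=1\}.$$
Any two of $a,b,\ell_{ab}$ determine the third. A counterclockwise triangle $abc$ has area $1/2$ exactly when $c\in\ell_{ab}$.

Identify nonvertical lines with points of $\mathbb R^2$ by slope and intercept. For fixed $a$, the map $\phi_a(b)=\ell_{ab}$ is then an invertible projective map with denominator $b_1-a_1$.

We use the Szemerédi–Trotter theorem [ST]: for $k\ge2$, the number of lines containing at least $k$ points of $P$ is $O(n^2/k^3+n/k)$.

### 6.1. A rigidity lemma

The following is a variant of the intersection property in [RS, §2.1].

**Lemma 9.** *Suppose that $b\ne b'$, $c\ne c'$ and $(b,b')\ne(c,c')$. Then at most three points $a$ off the line $bb'$ admit a point $\tilde a$ with $\ell_{ab}=\ell_{\tilde ac}$ and $\ell_{ab'}=\ell_{\tilde ac'}$.*

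*Proof.* Put $p=b-c$, $p'=b'-c'$, $e=b'-b$ and $e'=c'-c$, so that $p'-p=e-e'$. Put
$$\alpha(a)=1+[b-a,p],\qquad \alpha'(a)=1+[b'-a,p'].$$
The line $\ell_{ab}$ has equation $[b-a,x-c]=\alpha(a)$, and similarly for $\ell_{ab'}$. The two conditions therefore say
$$\tilde a=c+\frac{a-b}{\alpha(a)}=c'+\frac{a-b'}{\alpha'(a)}.$$
Both expressions are invertible projective maps of $a$.

Suppose that they agree at four points off $bb'$. If three of these points are collinear, the maps agree on that line. Otherwise the maps are equal. In either case they agree on a line $\Lambda\ne bb'$, so their linear lifts are proportional over $\Lambda$. Thus, for some $\mu\ne0$ and all $a\in\Lambda$,
$$\alpha'(a)=\mu\alpha(a),\qquad \mu\alpha(a)e'+(1-\mu)(a-b)=e.\tag{15}$$

*Case $\mu=1$.* Then $\alpha=\alpha'$ is a constant $\alpha_0$ on $\Lambda$, and $e=\alpha_0e'$. Constancy means that $p$ and $p'$ are multiples of the direction of $\Lambda$.

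If $\alpha_0=1$, then $p=p'\ne0$ and $[b-a,p]=[b'-a,p]=0$. If $\alpha_0\ne1$, then $p'-p=(\alpha_0-1)e'$, so $e$ and $e'$ are parallel to $\Lambda$. Hence $[e,p']=0$ and
$$0=\alpha'(a)-\alpha(a)=(\alpha_0-1)[b-a,e'].$$
Either way, every $a\in\Lambda$ lies on $bb'$, a contradiction.

*Case $\mu\ne1$.* By (15), $\alpha$ is nonconstant on $\Lambda$, and $\Lambda$ has direction $e'$. Differentiating (15) in this direction gives $[e',p]=(1-\mu)/\mu$ and $[e',p']=1-\mu$. Thus
$$[e',e]=[e',p'-p]=-(1-\mu)^2/\mu.$$
At the point $a\in\Lambda$ where $\alpha=\alpha'=0$, we have $a-b=e/(1-\mu)$ and $a-b'=\mu e/(1-\mu)$. Hence $[e,p]=1-\mu$ and $[e,p']=(1-\mu)/\mu$. Thus
$$[e',e]=[e,p'-p]=(1-\mu)^2/\mu,$$
again a contradiction. ∎

### 6.2. Partitions

**Lemma 10.** *Let $\mathcal L$ be a set of $m$ nonvertical lines, and let $r\ge1$. There are partitions of $P$ and of $\mathcal L$ such that:*

*(a) at most $n^2/r^2$ ordered pairs of distinct points, and at most $m^2/r^2$ ordered pairs of distinct lines, lie in a common part;*

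*(b) for each $a\in P$, the pairs $(b,\ell_{ab})\in P\times\mathcal L$ meet only $O(r^2)$ products of two parts.*

*Proof.* We use two standard facts about a squarefree polynomial $f$ of degree $O(r)$. First, the complement of its zero set $Z(f)$ has $O(r^2)$ components. Second, after removing $O(r^2)$ points, $Z(f)$ has $O(r^2)$ components, each an open arc on which $\nabla f\ne0$. (In generic coordinates, remove the solutions of $f=\partial_yf=0$ and use Bézout's theorem.)

By polynomial partitioning [GK], there is such an $f$ for which each component of $\mathbb R^2\setminus Z(f)$ contains at most $n/r^2$ points of $P$. Cut the arcs of $Z(f)$ further at every $(\lfloor n/r^2\rfloor+1)$-th point of $P$. This gives a set $W$ of $O(r^2)$ points such that each component of $Z(f)\setminus W$ also contains at most $n/r^2$ points of $P$.

Partition $P$ by these two kinds of components and the individual points of $W$. Do the same for $\mathcal L$, obtaining $f'$ and $W'$. This proves (a).

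For (b), let $f^*$ be the numerator of $f'\circ\phi_a$. Apply the two facts to the squarefree part of $(b_1-a_1)f(b)f^*(b)$, and cut its arcs also at $W\cup\phi_a^{-1}(W')$. This divides the plane into $O(r^2)$ regions, arcs and points. On each arc, every irreducible factor vanishes identically or nowhere. So on each of these sets outside the line $b_1=a_1$, the part containing $b$ and the part containing $\phi_a(b)$ are both constant. ∎

### 6.3. Counting

Call an ordered pair of distinct points of $P$ *light* if the line through them contains at most $\sqrt n$ points of $P$.

**Lemma 11.** *For any set $\mathcal L$ of $m$ nonvertical lines, the number $N$ of light pairs $(a,b)$ with $\ell_{ab}\in\mathcal L$ satisfies*
$$N\ll m^{2/5}n^{7/5}+mn^{1/2}+n^{5/3}.$$

*Proof.* Assume that $N\ge C_0n^{5/3}$ for a sufficiently large constant $C_0$. By Szemerédi–Trotter, only $O(n^2/j)$ light pairs lie on lines with more than $j$ points. So for some $j\ll n^2/N$, at least $N/2$ of our pairs lie on lines with at most $j$ points. Keep only these pairs.

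Apply Lemma 10 with $r^2=c_0N/n$. Choose the constant $c_0$ so small that the number of products in (b), summed over $a$, is at most $N/4$. Let $U$ and $U'$ be the sets of ordered pairs of distinct points and of distinct lines, respectively, that lie in a common part. Then
$$|U|\ll n^3/N,\qquad |U'|\ll m^2n/N.$$

By the pigeonhole principle, there are at least $N/4$ triples $(a,b,b')$ such that $(a,b)$ and $(a,b')$ were kept, $(b,b')\in U$, and $(\ell_{ab},\ell_{ab'})\in U'$. At most $j|U|\ll n^5/N^2$ of these triples are collinear. For large $C_0$, at least $N/8$ are therefore non-collinear.

For each non-collinear triple, join $(b,b')\in U$ to $(\ell_{ab},\ell_{ab'})\in U'$. Different triples give different edges, since $b$ and $\ell_{ab}$ determine $a$. By Lemma 9, two vertices of $U$ have at most three common neighbors. Cauchy–Schwarz gives
$$N\ll|U||U'|^{1/2}+|U'|\ll\frac{mn^{7/2}}{N^{3/2}}+\frac{m^2n}N,$$
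which implies the lemma. ∎

*Proof of Theorem 2.* Only $O(\sqrt n)$ lines contain more than $\sqrt n$ points, so only $O(n^{3/2})$ triangles have no light side. The number of the other triangles of area $1/2$ is at most
$$\sum_{(a,b)\text{ light}}|\ell_{ab}\cap P|.$$
Terms smaller than $n^{1/6}$ contribute at most $n^{13/6}$. Divide the others into dyadic ranges $k\le|\ell_{ab}\cap P|<2k$.

If $k>\sqrt n$, there are $O(n/k)$ possible lines, and each equals $\ell_{ab}$ for at most $n$ pairs. These ranges contribute $O(n^2\log n)$ in total.

If $n^{1/6}\le k\le\sqrt n$, apply Lemma 11 with $m\ll n^2/k^3$. The range contributes
$$O\bigl(n^{11/5}k^{-1/5}+n^{5/2}k^{-2}+n^{5/3}k\bigr).$$
Each of the three terms sums over these dyadic values of $k$ to $O(n^{13/6})$. ∎
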